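\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{{\rm i}}
\newcommand{\D}{\mathsf D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ex}{\mathbb E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norma}[1]{\left\|#1\right\|}

\begin{document}

\title{Boundary effects and mixing in a viscous fluid\\ driven by a randomly sliding wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations in a smooth bounded domain, with no body force. The fluid adheres to an impermeable wall which slides along itself with velocity $X(t)a(s)$. The profile $a$ is fixed and may be supported in an arbitrarily short arc, and $X$ is a single scalar diffusion. Under an explicit condition on $a$ we prove that, for every viscosity, there is a unique stationary measure and that it attracts the law of every solution. This covers Ornstein--Uhlenbeck speeds. For a superlinear restoring drift the convergence is exponential. The proof rests on the computation of an algebraic tail, created by the Dirichlet condition, in the time spectrum of the adjoint wall stress.
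\end{abstract}

\section{Introduction.}

Laboratory flows are usually set in motion through their boundary, while the ergodic theory of the two-dimensional Navier--Stokes equations deals almost entirely with random forces acting in the bulk (see \cite{KS12}). Here we study a fluid driven only by an impermeable wall, on which
\begin{equation}\label{wall}
u=X(t)\,a(s)\,\tau(s)\ .
\end{equation}
In this formula $\tau$ is the unit tangent, $a$ is a fixed profile and $X$ is a scalar diffusion. One may think of a driven cavity whose lid has a fluctuating speed; a wall with Ornstein--Uhlenbeck speed was used as a model of shear turbulence in \cite{FJP21}. We ask whether this one source of randomness selects a unique statistical steady state at every Reynolds number.

We prove that it does, under a condition on $a$ which involves neither the viscosity nor the shape of the domain. For instance, $a$ can be the standard bump function on an arbitrarily short arc.

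The closest earlier result is due to Shirikyan \cite{Shi21}. He proved exponential mixing for a bounded noise acting on an arc of the boundary. That noise is infinite dimensional in space and has a normal component, so that fluid is injected and withdrawn. For body forces, Hairer and Mattingly \cite{HM06,HM08} proved mixing on the torus with four forced modes, and \cite{KNS20} treats bounded degenerate noises. With no-slip walls, the results of \cite{GMR17,BKS20} need a number of forced modes which grows as the viscosity decreases. Localized body forces of infinite rank are treated in \cite{Shi15} and, with slip conditions, in \cite{LXZ26}. To our knowledge, uniqueness at arbitrary viscosity was known neither for a boundary noise of fixed finite rank nor for a tangential boundary noise of any rank.

There are two obstacles. First, away from the wall the response to fast variations of $X$ is a potential flow, and the interaction of two potential flows is absorbed by the pressure. So the interior gives no Lie brackets of the kind used in \cite{HM06}. Second, a tangential noise is dual to the shear stress of the adjoint flow, whereas unique continuation from the boundary \cite{FL96} also requires the pressure.

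We overcome both with an idea taken from the work of Bambusi, Carati and Penati \cite{BCP09} on chains of oscillators. There a quadratic interaction is incompatible with the Dirichlet condition. The incompatibility does not change the leading dynamics, but it creates a small correction whose Fourier coefficients decay only as a power and can be computed explicitly. Those authors also mention the analogy with the Navier--Stokes equations. We use a tail of this kind, now in the time frequency, as a source of information: if a signal vanishes identically, the coefficient of its tail must vanish. For the adjoint wall stress the first tail gives enough relations to annihilate the shear stress on the moving wall. Once it has disappeared, the next tail gives the pressure. No estimate of \cite{BCP09} is needed.

Our result has some limits. The constants are not explicit, we obtain no rate of convergence when $X$ is Gaussian, and profiles which are equal to a nonzero constant on an arc are not covered.

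Several other ingredients are borrowed. The first tail is a form of Rayleigh's steady streaming (see \cite{Ril01}). The use of the roughness of the noise to split a non-adapted identity comes from \cite{MP06}; see also \cite{FS13}. The Stone--Weierstrass theorem was used for saturation in \cite{HM11,BDP26}. The passage from linearized controllability to mixing combines ideas of \cite{HM06,KNS20,BKS20} with the theorem of \cite{HMS11}.

Sect.~\ref{S2} contains the model and the statements. The tails are computed in sect.~\ref{S3}. We deduce controllability in sect.~\ref{S4} and mixing in sect.~\ref{S5}. Three auxiliary lemmas are proved in the appendix.

\section{Main result}\label{S2}

\subsection{The model.}

Let $\Omega\subset\R^2$ be a bounded connected open set with $C^\infty$ boundary $\Gamma$. Let $n$ be the inner unit normal and $\tau$ the unit tangent such that $(\tau,n)$ is positively oriented. We write $s$ for the arclength, $h'=\partial_sh$ for functions on $\Gamma$, and $\oint$ for $\int_\Gamma ds$. Given a real function $a\in C^\infty(\Gamma)$, we consider
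\begin{gather}
\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u|_\Gamma=X(t)\,a\,\tau,\label{NS}\\
dX=F(X)\,dt+\sigma\,dW\ .\label{SDE}
\end{gather}
Here $\nu,\sigma>0$, $W$ is a real Brownian motion, and $F$ is a polynomial of odd degree $d$ with negative leading coefficient. For $d=1$ the speed is an Ornstein--Uhlenbeck process with arbitrary mean and variance.

Let $H$ be the space of divergence free $L^2$ fields tangent to $\Gamma$, and $\Pi$ the orthogonal projector onto $H$. Put $V=H\cap H^1_0$, and let $A=-\Pi\Delta$ be the Stokes operator, with domain $V\cap H^2$. The norms of $L^2$ and $H^k$ are $\norma\cdot$ and $\norma\cdot_k$. By lemma \ref{A1}, the pair $\zeta=(u,X)$ is a Feller Markov process in $\Hc=H\times\R$. We denote its transition probabilities by $P_t(\zeta,\cdot)$.

\begin{definition}
Put $\Gamma_a=\{a\neq0\}$ and $\gamma_k=(a\partial_s)^ka'$ for $k\geq0$. The profile $a$ is \emph{separating} if $\Gamma_a\neq\emptyset$ and the functions $\gamma_k$ separate the points of $\Gamma_a$.
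\end{definition}

\begin{remark}\label{examples}
By lemma \ref{A3}, $a$ is separating in each of the following cases.
\begin{itemize}
\item[(a)] $\Gamma_a$ is an open arc, on which $a$ is an analytic function of $s$. An example is $a=\exp(-1/(r^2-s^2))$ for $|s|<r$, extended by zero, with $r$ as small as one wishes.
\item[(b)] $a$ is analytic in $s$ on one component of $\Gamma$ and zero on the others, and no map $s\mapsto c\pm s$ of that component, except the identity, preserves the vector field $a\partial_s$.
\end{itemize}
\end{remark}

Rescaling $t$, $u$ and $X$ multiplies $a$ by a constant and preserves all our assumptions. In the proofs we therefore take $\nu=\sigma=1$.

\subsection{The phenomenon.}

This subsection is heuristic and is not used in the proofs. The component of $X$ of frequency $\xi\gg1$ moves the fluid in a layer of width $\xi^{-1/2}$. Let $\varphi$ solve the adjoint of the linearized equation, let $b_0$ be its shear stress on $\Gamma$, and put $\beta_h(t)=\oint b_0(t)h$. The interaction of $\varphi$ with the layer limits the smoothness of $\beta_h$. Near a time $t_0$ one finds
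\begin{equation}\label{heur}
\hat\beta_h(\xi)\simeq\frac1\xi\left(\frac\im2\,\beta_{ah'-a'h}(t_0)-\frac32\,\beta_{(ah)'}(t_0)\right)\hat X(\xi)\ .
\end{equation}
A direction which the noise cannot reach corresponds to a $\varphi$ with $\beta_a\equiv0$. The coefficient in \eqref{heur} is complex, so each relation $\beta_h\equiv0$ produces \emph{two} new ones, with $h$ replaced by $ah'$ and by $a'h$. Iterating, we can multiply $h$ by any polynomial in the $\gamma_k$. This explains the definition above.

\subsection{Statement of the results.}

For a signed measure on $\Hc$, let $\norma\cdot_*$ be the supremum of its integrals over the $1$-Lipschitz functions bounded by $1$.

\begin{theorem}\label{mixing}
Let $a$ be separating. For all $\nu,\sigma>0$ the system \eqref{NS}--\eqref{SDE} has a unique stationary measure $\mathfrak m$, and
\begin{equation}\label{conv}
\lim_{t\to\infty}\norma{P_t(\zeta,\cdot)-\mathfrak m}_*=0
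\end{equation}
uniformly for $\zeta$ in bounded sets of $\Hc$. If $d\geq3$, there are $C,c>0$ such that
\begin{equation}\label{expo}
\norma{P_t(\zeta,\cdot)-\mathfrak m}_*\leq C(1+\norma\zeta)^Ce^{-ct}\ ,\qquad t\geq0,\ \zeta\in\Hc\ .
\end{equation}
\end{theorem}

The main step concerns the equation linearized with respect to the speed of the wall:
\begin{equation}\label{lin}
\begin{gathered}
\partial_tv-\nu\Delta v+u\cdot\nabla v+v\cdot\nabla u+\nabla p=0,\qquad\operatorname{div}v=0,\\
v|_\Gamma=c(t)\,a\,\tau,\qquad v(0)=0\ .
\end{gathered}
\end{equation}

\begin{theorem}\label{control}
Let $a$ be separating. Almost surely, for every initial datum in $\Hc$, the set of the values $v(1)$ of the solutions of \eqref{lin}, with $c\in C_c^\infty(0,1)$, is dense in $H$.
\end{theorem}

\begin{remark}
For analytic profiles in a disc the assumption of theorem \ref{control} is also necessary. Indeed, if $a$ is not separating, then by remark \ref{examples} the field $a\tau$ is invariant under a nontrivial rotation or reflection. For $u(0)=0$, all the solutions of \eqref{lin} have the same symmetry.
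\end{remark}

\section{The boundary layer construction.}\label{S3}

This section is deterministic. We assume that $X\in C^\alpha[0,1]$ for every $\alpha<1/2$, and we extend it to a compactly supported function on $\R$ with the same regularity. We let $u$ be any solution of \eqref{NS} on $[0,1]$.

\subsection{Preliminaries and main claim.}

We use the following notation.

\begin{itemize}
\item In a collar of $\Gamma$ the coordinates are $(s,y)$, where $y$ is the distance from $\Gamma$. The area element is $J\,ds\,dy$, with $J=1-\kappa y$ and $\kappa$ the curvature. We put $\nabla^\perp=(\partial_2,-\partial_1)$, so that $\nabla^\perp E$ has components $\partial_yE$ along $\tau$ and $-J^{-1}\partial_sE$ along $n$. A divergence free field tangent to $\Gamma$ satisfies
\begin{equation}\label{div}
Jv_n=-\int_0^y\partial_sv_\tau\,dy\ .
\end{equation}

\item For $\varphi\in V$ put $\D\varphi=\nabla\varphi+\nabla\varphi^T$. With $\langle\cdot,\cdot\rangle$ the bilinear $L^2$ pairing, and $u,v\in H^1$ divergence free, put
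\begin{equation}\label{T}
T(\varphi;u,v)=-\langle\D\varphi\,u,v\rangle=\langle\varphi,u\cdot\nabla v+v\cdot\nabla u\rangle\ .
\end{equation}
If $u$ and $v$ are gradients, then $T(\varphi;u,v)=\langle\varphi,\nabla(u\cdot v)\rangle=0$.

\item From now on $\varphi\in C((0,1];H)\cap L^2_{loc}((0,1];V)$ is a real solution of the adjoint equation
\begin{equation}\label{adj}
-\partial_t\varphi-\Delta\varphi+\nabla\pi=\D\varphi\,u\ .
\end{equation}
We put $b_0=\partial_y\varphi_\tau|_\Gamma$, $b_1=\partial_y^2\varphi_\tau|_\Gamma$ and $\beta_h=\oint b_0h$.

\item $C^\alpha Y$ is the space of the functions from $(0,1)$ to $Y$ which are locally of class $C^\alpha$. The notation $L^\infty Y$ is also local in time.

\item Fix a nonzero $\vartheta\in C_c^\infty(1,2)$. Given $t_0\in(0,1)$, take $\chi\in C_c^\infty(0,1)$ equal to $1$ near $t_0$. For a function $\phi(t)$ and a family $M(\xi)$ of linear maps acting on its values, put
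\begin{equation}\label{bracket}
[M\phi]=\frac1{2\pi}\int\vartheta(\ell^2\xi)M(\xi)\widehat{\chi\phi}(\xi)e^{\im\xi t_0}d\xi=\int K(t_0-t)\chi(t)\phi(t)\,dt\ .
\end{equation}
The small parameter $\ell$ is the width of the layer. For $\xi\asymp\ell^{-2}$ we put
\[
\omega=e^{\im\pi/4},\qquad\mu=\omega\xi^{1/2},\qquad\varpi=(1+y/\ell)^{-10}.
\]
\end{itemize}

\emph{An estimate on a function of $\xi$ is always meant to hold also after applying any power of $\xi\partial_\xi$.} If $M=O(\ell^r)$, the kernel $K$ has zero integral and is $O(\ell^{r-2}(1+|t|/\ell^2)^{-N})$ for every $N$. Therefore
\begin{equation}\label{holder}
M=O(\ell^r),\quad\phi(t)-\phi(t_0)=O(|t-t_0|^\alpha)\quad\Longrightarrow\quad[M\phi]=O(\ell^{r+2\alpha})\ .
\end{equation}
The errors made in changing $\chi$, or in replacing $\partial_t$ by $\im\xi$, are $O(\ell^N)$ for every $N$. Errors of this size will not be written.

\begin{theorem}\label{tail}
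One has $\varphi\in C^0H^3\cap C^1V$. For $t_0\in(0,1)$ and real $h\in C^\infty(\Gamma)$ the following holds as $\ell\to0$.
\begin{itemize}
\item[1)] With $b_0=b_0(t_0)$,
\begin{equation}\label{tail1}
[\xi\beta_h]=\left(\frac\im2\oint b_0\,(ah'-a'h)-\frac32\oint b_0\,(ah)'\right)[X]+O(\ell^{6/5})\ .
\end{equation}
\item[2)] If $b_0=0$ on $(0,1)\times\supp a$ and $\supp h\subset\supp a$, then, with $b_1=b_1(t_0)$,
\begin{equation}\label{tail2}
0=[\xi^{3/2}\beta_h]=-\frac{3\omega}2\left(\oint b_1\,(a'h-\im ah')\right)[X]+O(\ell^{6/5})\ .
\end{equation}
\end{itemize}
\end{theorem}

The proof has three steps. We describe the linear layer, then we show that the nonlinear corrections are smoother in time than $X$, and finally we compute the interaction of two layers. The second step is the delicate one, since it needs a cancellation in the adjoint equation (lemma \ref{regphi}).

\subsection{The Stokes layer.}

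For real $h\in C^\infty(\Gamma)$ and $|\arg\mu|\leq\pi/3$, define $E_h(\mu)$, $\nabla q_h$ and $Z_h(\mu)\in H\cap H^2$ by
\begin{align*}
\Delta E_h&=\mu^2E_h, & E_h|_\Gamma&=h,\\
\Delta q_h&=0, & \partial_yq_h|_\Gamma&=-h',\\
\Pi\Delta Z_h&=\mu^2Z_h, & Z_h|_\Gamma&=h\tau,
\end{align*}
and put $U_h=\nabla q_h-\nabla^\perp E_h$. Let $\chi_0(y)$ be supported in the collar and equal to $1$ near $\Gamma$.

\begin{lemma}\label{layer}
There are real smooth functions $e_j(s,y)$ and $h_j(s)$, with $e_0=J^{-1/2}h$, $h_0=h$, and $e_j=0$ for $s\notin\supp h$, such that as $|\mu|\to\infty$
\begin{equation}\label{expansion}
E_h\sim\chi_0\,e^{-\mu y}\sum_{j\geq0}\mu^{-j}e_j\ ,\qquad Z_h\sim\sum_{j\geq0}\mu^{-j-1}U_{h_j}\ .
\end{equation}
This means that, for each $N$, all sufficiently long partial sums give an error $O(|\mu|^{-N})$ in $C^N(\overline\Omega)$.
\end{lemma}

\proof Solve the equations $(2\partial_y+\Delta y)e_j=\Delta e_{j-1}$, with $e_{-1}=0$, $e_0|_\Gamma=h$ and $e_j|_\Gamma=0$ for $j\geq1$. Since $\Delta y=\partial_yJ/J$, one has $e_0=J^{-1/2}h$. The partial sums have boundary value $h$ and solve the equation for $E_h$ to arbitrarily high order. By the resolvent estimate and elliptic regularity, solving the Dirichlet problem in a given Sobolev space costs only a fixed power of $|\mu|$. This gives the first expansion.

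The field $U_h$ is divergence free and tangent to $\Gamma$. Moreover $(\mu^2-\Delta)U_h=\mu^2\nabla q_h$, so $U_h$ solves the equation of $Z_h$. Its tangential trace has an expansion $\mu h+\sum_{j\geq0}\mu^{-j}R_jh$, with real operators $R_j$ on $C^\infty(\Gamma)$. We choose $h_1,h_2,\dots$ recursively so that the second series has trace $h\tau$ to all orders. A residual trace $r\tau$ is lifted by $\nabla^\perp(\chi_0yr)$, and we conclude as before, using the Stokes resolvent. \qed

The remainders are holomorphic in $\mu$. By Cauchy's estimates the expansions can thus be differentiated in $\xi$ along $\mu=\omega\xi^{1/2}$. Put
\[
f(y)=\frac{1-e^{-\mu y}}\mu,\qquad g(y)=1-e^{-\bar\mu y},\qquad L=-\nabla^\perp\overline{E_h}\ ,
\]
so that $\overline{U_h}=\nabla q_h+L$. For $f$ and $g$ a prime denotes $\partial_y$. From \eqref{expansion} and \eqref{div} we get, in the collar,
\begin{equation}\label{profiles}
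\begin{aligned}
(Z_a)_\tau&=af'+O(\ell), & (Z_a)_n&=-a'f+O(\ell y),\\
L_\tau&=hg'+O(\varpi), & L_n&=h'(1-g)+O(\ell\varpi).
\end{aligned}
\end{equation}
These formulae can be differentiated in $s$. Up to a negligible error, $L$ is supported in the part of the collar which lies over $\supp h$.

Define $z$ by $\hat z(\xi)=Z_a(\sqrt{\im\xi})\hat X(\xi)$, $\xi\in\R$. This field solves the linear Stokes system with the boundary condition \eqref{wall}. Its low frequency part is smooth. Let $z_\ell$, with $\ell$ dyadic, be its Littlewood--Paley component of frequency $|\xi|\asymp\ell^{-2}$. Lemma \ref{layer} and the argument of \eqref{holder} give, for $\alpha<1/2$,
\begin{equation}\label{zl}
|\partial_t^i\partial_s^j\partial_y^kz_\ell|\leq C\ell^{2\alpha-2i}(\ell+\ell^{-k}\varpi)\norma X_{C^\alpha}\ .
\end{equation}
Away from $\Gamma$ all space derivatives obey this bound without the term $\ell^{-k}\varpi$. Since $\norma\varpi_{L^p}\leq C\ell^{1/p}$, summing over $\ell$ with $\alpha$ close to $1/2$ gives
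\begin{equation}\label{regz}
\begin{gathered}
z\in C^{1/5}(H^1\cap L^\infty)\cap C^{3/5}L^4\cap C^{7/10}L^2\cap C^0(H^{5/4}\cap W^{1,4}),\\
\chi_0\partial_sz\in C^0L^\infty\cap C^{7/10}L^2,\qquad y\nabla z\in C^{7/10}L^2\ .
\end{gathered}
\end{equation}

\subsection{Smoothness of the nonlinear corrections.}

Put $w=u-z$, $B=\Pi(u\cdot\nabla u)$ and $B^*=\Pi(\D\varphi\,u)$. Then
\begin{equation}\label{wphi}
\partial_tw+Aw=-B\ ,\qquad-\partial_t\varphi+A\varphi=B^*\ .
\end{equation}
We use the following facts on $\pm\partial_tv+Av=\phi$, valid locally in time for $0\leq\beta\leq1$ (see \cite{Lun95}). If $\phi\in L^\infty D(A^{-\epsilon})$, then $v\in C^\alpha D(A^\beta)$ for $\alpha+\beta<1-\epsilon$. If $\phi\in C^\theta H$ with $0<\theta<1$, then
\begin{equation}\label{schauder}
v\in C^{1+\theta-\beta}D(A^\beta)\ ,\qquad\beta\neq\theta\ .
\end{equation}
We also use the regularity of the stationary Stokes problem: $Av\in H^r$ implies $v\in H^{r+2}$ for $r\geq0$ (see \cite{Tem01}).

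\begin{lemma}\label{regw}
One has $B\in C^{3/5}H$, $w\in C^1V$ and $u\in C^{7/10}L^2$. In the collar, locally uniformly in time,
\begin{equation}\label{ubound}
|u_\tau|+|\partial_su_\tau|\leq C\ ,\qquad|u_n|\leq Cy\ .
\end{equation}
\end{lemma}

\proof By lemma \ref{A1}, $u\in L^\infty H^1$. Hence $u\cdot\nabla u\in L^\infty L^p$ for all $p<2$, and $B\in L^\infty D(A^{-\epsilon})$ for all $\epsilon>0$. It follows that $w\in C^{1/5}D(A^{3/4})$. Thus $u\in C^{1/5}(H^1\cap L^\infty)$ and $B\in C^{1/5}H$. By \eqref{schauder},
\[
w\in C^{1/5}D(A)\cap C^{7/10}V\cap C^1H^{1/4}\ .
\]
Since $u\in C^0H^{5/4}$, we also have $B\in C^0H^{1/4}$. So $w\in C^0H^{9/4}$, and $\nabla w$ is bounded. Together with \eqref{regz} and \eqref{div}, this gives \eqref{ubound}.

Let $\delta$ denote the increment between two times. By \eqref{ubound},
\[
\norma{\delta B}\leq C\left(\norma{\delta u}_{L^4}\norma{\nabla u}_{L^4}+\norma{\delta w}_1+\norma{\chi_0\partial_s\delta z}+\norma{y\nabla\delta z}\right).
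\]
Hence $B\in C^{3/5}H$. The other claims follow from \eqref{schauder} and \eqref{regz}. \qed

\begin{lemma}\label{regphi}
One has $B^*\in C^{7/8}H$ and $\varphi\in C^{7/8}H^2\cap C^1V\cap C^0H^3$.
\end{lemma}

\proof Since $u$ is locally bounded, the $H^1$ energy estimate gives $\varphi\in L^\infty V$. We then get in turn $B^*\in L^\infty H$, $\varphi\in C^{1/5}V$, $B^*\in C^{1/5}H$, and $\varphi\in C^{1/5}D(A)\cap C^{7/10}V$.

We claim that, for $\phi\in D(A)$,
\begin{equation}\label{cancel}
\norma{\Pi(\D\phi\,Z_a)}\leq C\ell\norma\phi_2\ .
\end{equation}
By \eqref{expansion}, $Z_a=-\mu^{-1}\nabla^\perp E_a+O(\ell)$ in $L^\infty$. With $\operatorname{curl}\phi=\partial_1\phi_2-\partial_2\phi_1$ one has the identity
\[
\D\phi\,\nabla^\perp E_a=2\nabla^\perp E_a\cdot\nabla\phi+E_a\nabla\operatorname{curl}\phi-\nabla(E_a\operatorname{curl}\phi)\ .
\]
The last term is annihilated by $\Pi$, and $E_a$ is bounded. The first term is bounded pointwise by $C(|\nabla\phi|+|\chi_0\partial_s\phi|/y)$. As $\partial_s\phi$ vanishes on $\Gamma$, Hardy's inequality gives \eqref{cancel}.

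By \eqref{cancel}, $\norma{\Pi(\D\phi\,z_\ell)}\leq C\ell^{1+2\alpha}\norma\phi_2$, and a time derivative costs a factor $\ell^{-2}$. Summing over $\ell$, we obtain
\[
\norma{\delta B^*}\leq C\left(\norma{\delta\varphi}_1+\norma{\delta w}_1+|\delta t|^{7/8}\right).
\]
So $B^*\in C^{7/10}H$, hence $\varphi\in C^1V$. The same inequality now gives $B^*\in C^{7/8}H$, hence $\varphi\in C^{7/8}D(A)$. Finally $B^*\in C^0H^1$, because $u\in C^0H^{5/4}$. Thus $A\varphi=\partial_t\varphi+B^*\in C^0H^1$ and $\varphi\in C^0H^3$. \qed

The resolvents $(\pm\im\xi+A)^{-1}$ are $O(\ell^2)$ on $H$. So \eqref{wphi} and \eqref{holder} imply, for any family $M=O(1)$ of linear forms on $H$,
\begin{equation}\label{small}
[Mw]=O(\ell^{16/5})\ ,\qquad[M\varphi]=O(\ell^{15/4})\ .
\end{equation}

\subsection{Computation of the tails.}

We treat the two parts of theorem \ref{tail} together. We put $k=0$ in part 1), and $k=1$ under the assumptions of part 2). We write $\varphi_*=\varphi(t_0)$ and $u_*=u(t_0)$, and $\delta$ is now the increment from $t_0$ to $t$.

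For $\phi\in V$ the components of $\D\phi$ in the collar are
\[
\D_{\tau\tau}=-\D_{nn}=2J^{-1}(\partial_s\phi_\tau-\kappa\phi_n),\qquad\D_{\tau n}=\partial_y\phi_\tau+J^{-1}(\partial_s\phi_n+\kappa\phi_\tau)\ .
\]
An integration by parts in $s$ gives
\begin{multline}\label{Tcollar}
T(\phi;v,L)=\iint\Big(2\phi_\tau\,\partial_s(v_\tau L_\tau)-J\D_{\tau n}(v_\tau L_n+v_nL_\tau)\\
+2\kappa\phi_nv_\tau L_\tau-J\D_{nn}v_nL_n\Big)\,ds\,dy\ .
\end{multline}

\begin{lemma}\label{freeze}
For every real $r$,
\[
[\xi^rT(\varphi;u,\overline{U_h})]=[\xi^rT(\varphi_*;Z_a,\overline{U_h})\,X]+O(\ell^{k-2r+11/5})\ .
\]
\end{lemma}

\proof The factor $\xi^r$ multiplies all the bounds below by $\ell^{-2r}$, so we take $r=0$. We split
\begin{multline*}
T(\varphi;u,\overline{U_h})=T(\varphi_*;z,\overline{U_h})+T(\varphi_*;w,\overline{U_h})\\
+T(\delta\varphi;u_*,\nabla q_h)+T(\delta\varphi;\delta u,\nabla q_h)+T(\delta\varphi;u,L)\ .
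\end{multline*}
The first term gives the main term of the statement.

The norm of $\nabla\varphi_*(\cdot,y)$ in $L^2(\supp h)$ is $O(y^k)$. Hence $\norma{\D\varphi_*\overline{U_h}}=O(\ell^{(k-1)/2})$, and by \eqref{small} the second term contributes $O(\ell^{(k-1)/2+16/5})$.

By the second formula in \eqref{T}, the third term is a bounded linear form on $H$ applied to $\delta\varphi$. It contributes $O(\ell^{15/4})$.

The fourth term is at most $C\norma{\delta\varphi}_1\norma{\delta u}\leq C|t-t_0|^{17/10}$. It contributes $O(\ell^{17/5})$.

For the last term, \eqref{Tcollar}, \eqref{ubound} and \eqref{profiles} give
\[
|T(\delta\varphi;u,L)|\leq C\iint_{s\in\supp h}\frac{\ell^{-1}|\delta\varphi|+|\nabla\delta\varphi|}{(1+y/\ell)^9}\,ds\,dy\ .
\]
In $L^2(\supp h)$ the functions $\nabla\delta\varphi(\cdot,y)$ and $\delta\varphi(\cdot,y)/y$ have norm at most $Cy^{k/2}\norma{\delta\varphi}_2$, because for $k=1$ the gradient of $\delta\varphi$ vanishes on $\supp h$. So the integral is at most $C\ell^{1+k/2}|t-t_0|^{7/8}$. The kernel associated with $L$ in \eqref{bracket} obeys the pointwise bounds of $L$, multiplied by $C\ell^{-2}(1+|t|/\ell^2)^{-N}$. The contribution is therefore $O(\ell^{k/2+11/4})$.

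For $k=0,1$ the four exponents are at least $k+11/5$. \qed

\begin{lemma}\label{symbol}
One has $T(\varphi_*;Z_a,\overline{U_h})=C_k(h)\,\xi^{-(k+1)/2}+O(\ell^{k+3/2})$, where, with $b_k=b_k(t_0)$,
\[
C_0(h)=-\frac\omega2\oint b_0\big(ah'-a'h+3\im(ah)'\big),\qquad C_1(h)=\frac32\oint b_1(a'h-\im ah')\ .
\]
\end{lemma}

\proof Since $\varphi_*\in V\cap H^3$, Taylor's formula in $y$ and \eqref{div} give, for the components of $\varphi_*$ and $\D\varphi_*$,
\begin{equation}\label{taylor}
\begin{aligned}
\varphi_\tau&=b_k\frac{y^{k+1}}{k+1}+O(y^{k+3/2}), & \varphi_n&=O(y^{k+3/2}),\\
\D_{\tau n}&=b_ky^k+O(y^{k+1/2}), & \D_{\tau\tau}&=-\D_{nn}=O(y^{k+1/2}).
\end{aligned}
\end{equation}
For $k=0$ this holds in $L^2(\Gamma)$. For $k=1$ it holds in $L^2(\supp a)$, where $b_0=b_0'=0$ almost everywhere. Inserting \eqref{taylor} and \eqref{profiles} in \eqref{Tcollar}, we get, up to $O(\ell^{k+3/2})$,
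\begin{equation}\label{ZL}
T(\varphi_*;Z_a,L)=\oint b_k\int_0^\infty y^k\Big(\frac{2y}{k+1}(ah)'f'g'+ah'f'(g-1)+a'hfg'\Big)dy\ .
\end{equation}

We turn to $T(\varphi_*;Z_a,\nabla q_h)$. The potential parts of $Z_a$ do not contribute to it, so it is asymptotic to $\sum_j\mu^{-j}N(a_j)$, where
\[
N(e)=T(\varphi_*;-\mu^{-1}\nabla^\perp E_e,\nabla q_h)\ .
\]
One has $-\mu^{-1}\nabla^\perp E_e=ef'\tau+O(\ell\varpi)$ and $\partial_yq_h=-h'+O(y)$. Hence, whenever \eqref{taylor} holds with index $i\in\{0,1\}$ on $\supp e$,
\[
N(e)=\oint b_i\,eh'\int_0^\infty y^if'\,dy+O(\ell^{i+3/2})\ .
\]
We use this with $i=k$ for $a_0=a$, and with $i=0$ for the other $a_j$. The terms with $j\geq1$ are $O(\ell^{k+3/2})$; for $k=1$ this is because $b_0h'=0$. So the effect of adding $T(\varphi_*;Z_a,\nabla q_h)$ to \eqref{ZL} is to replace $g-1$ by $g$.

By scaling, the sum equals $\xi^{-(k+1)/2}\oint b_k\big(2I_1(ah)'+I_2\,ah'+I_3\,a'h\big)$, where the following integrals are evaluated at $\xi=1$:
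\[
\begin{array}{c|ccc}
 & I_1=\int\frac{y^{k+1}}{k+1}f'g' & I_2=\int y^kf'g & I_3=\int y^kfg'\\[2pt] \hline
k=0 & \bar\omega/2 & \bar\omega-1/\sqrt2 & 1/\sqrt2\\
k=1 & (1-\im)/4 & -\im-1/2 & 1+\im/2
\end{array}
\]
Here we used $\omega\bar\omega=1$ and $\omega+\bar\omega=\sqrt2$. The coefficients of $ah'$ and $a'h$ are $2I_1+I_2$ and $2I_1+I_3$. For $k=0$ they equal $-\frac\omega2(1+3\im)$ and $\frac\omega2(1-3\im)$. For $k=1$ they equal $-\frac{3\im}2$ and $\frac32$. \qed

\medskip\noindent{\it Conclusion of the proof of theorem \ref{tail}.} Multiplying \eqref{adj} by $v\in H\cap H^1$ gives
\begin{equation}\label{green}
\langle\partial_t\varphi,v\rangle-\langle\nabla\varphi,\nabla v\rangle=\oint b_0v_\tau+T(\varphi;u,v)\ .
\end{equation}
We apply this inside \eqref{bracket}, with $v=\overline{Z_h}$. The left hand side becomes $\langle\varphi,(\im\xi+\Delta)\overline{Z_h}\rangle$, which is zero since $\bar\mu^2=-\im\xi$. As $\bar\mu^{-1}=\omega\xi^{-1/2}$, \eqref{expansion} yields
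\[
[\xi^r\beta_h]\sim-\sum_{j\geq0}\omega^{j+1}\big[\xi^{r-(j+1)/2}\,T(\varphi;u,\overline{U_{h_j}})\big]\ .
\]
By \eqref{holder} and lemmas \ref{freeze} and \ref{symbol} with $k=0$, the term of index $j$ is $O(\ell^{j-2r+2+2\alpha})$ for every $\alpha<1/2$.

For $r=1$ only $j=0$ matters. We get $[\xi\beta_h]=-\omega C_0(h)[X]+O(\ell^{6/5})$, which is \eqref{tail1}.

For part 2) take $r=3/2$. We apply the lemmas with $k=1$ to $h$, and with $k=0$ to $h_1$:
\[
[\xi^{3/2}\beta_h]=-\big(\omega C_1(h)+\omega^2C_0(h_1)\big)[X]+O(\ell^{6/5})\ .
\]
Since $b_0=0$ on $\supp a$, we have $C_0(h_1)=0$, and \eqref{tail2} follows. \qed

\section{Proof of Theorem \ref{control}}\label{S4}

Call $t_0$ a \emph{rough time} if $\limsup_{\ell\to0}\ell^{-1}|[W]|>0$. By Brownian scaling, $\ell^{-1}[W]$ converges in law to a Gaussian variable with no atom at $0$. So a fixed $t_0$ is almost surely rough. We fix a path $W$ which is H\"older of every exponent less than $1/2$, and for which all rational times in $(0,1)$ are rough. Since $X-W$ is $C^1$, we have $[X]=[W]+O(\ell^2)$. Thus at a rational time
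\begin{equation}\label{rough}
C\,[X]=O(\ell^{6/5})\quad\Longrightarrow\quad C=0\ .
\end{equation}

Let $\varphi(1)\in H$ be orthogonal to all the values $v(1)$, and solve \eqref{adj} backwards. By \eqref{lin} and \eqref{green}, $\frac d{dt}\langle\varphi,v\rangle=c\,\beta_a$. Hence $\int c\,\beta_a\,dt=0$ for all $c$, that is $\beta_a\equiv0$. We have to show that $\varphi=0$.

\begin{lemma}\label{shear}
One has $b_0=0$ on $(0,1)\times\supp a$.
\end{lemma}

\proof Let $\mathcal M$ be the space of the real $h\in C^\infty(\Gamma)$ such that $\beta_h\equiv0$. It contains $a$. If $h\in\mathcal M$, then by \eqref{rough} the coefficient in \eqref{tail1} vanishes at rational times, and by continuity at all times. Taking its real and imaginary parts we find that $(ah)'$ and $ah'-a'h$ belong to $\mathcal M$. So do $ah'$ and $a'h$.

If multiplication by $\gamma$ preserves $\mathcal M$, then so does multiplication by $a\gamma'$, because $a\gamma'h=a(\gamma h)'-\gamma\,ah'$. Therefore $\mathcal M$ contains the product of $a$ with any polynomial in the $\gamma_k$.

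Fix $t$ and consider the continuous map $\boldsymbol\gamma=(\gamma_k):\Gamma\to\R^{\mathbb N}$. By the Stone--Weierstrass theorem, the image of the measure $ab_0\,ds$ under $\boldsymbol\gamma$ is zero. This measure is carried by $\Gamma_a$, where $\boldsymbol\gamma$ is injective. Evaluating the image on $\boldsymbol\gamma(Q)$ we get $\int_Qab_0\,ds=0$ for every compact $Q\subset\Gamma_a$. Since $b_0$ is continuous, the lemma follows. \qed

Part 2) of theorem \ref{tail} now applies. By \eqref{rough} and continuity, $\oint b_1a'h=0$ for all $t$ and all $h$ supported in $\Gamma_a$. Since $a$ is separating, there is an open arc $I\subset\Gamma_a$ on which $a'\neq0$. So $b_0=b_1=0$ on $(0,1)\times I$.

On $I$ we thus have $\varphi=\partial_t\varphi=0$, $\nabla\varphi=0$ and $(\Delta\varphi)_\tau=b_1=0$. All the terms of \eqref{adj} belong to $C^0H^1$, and the tangential trace of this equation gives $\partial_s\pi=0$ on $I$. We normalize $\pi$ so that it vanishes on $I$.

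Let $\widetilde\Omega$ be the union of $\Omega$ and a small disc centred on $I$, and extend $\varphi$ and $\pi$ by zero. Then $\varphi\in C^0H^2\cap C^1H^1$ and $\pi\in C^0H^1$ in $\widetilde\Omega$. On compact time intervals they satisfy $|(\partial_t+\Delta)\varphi-\nabla\pi|\leq C|\nabla\varphi|$. By lemma \ref{A2}, $\varphi(t)=0$ for $0<t<1$. Hence $\varphi(1)=0$, and the theorem is proved. \qed

\section{Proof of Theorem \ref{mixing}}\label{S5}

\subsection{A priori estimates.}

We use Hopf's extension of the boundary datum (see \cite{Tem01}), with a width which depends on the speed. Let $\theta\in C_c^\infty[0,1)$ satisfy $\theta(r)=r$ near $0$. With $\langle X\rangle=(1+X^2)^{1/2}$, put
\[
G_\delta=\nabla^\perp\big(a\,\delta\,\theta(y/\delta)\big),\qquad\G(X)=XG_{\delta_0/\langle X\rangle},\qquad\tilde u=u-\G(X)\ .
\]
With $m=\max(4,d+1)$, define
\[
\Phi=1+\norma{\tilde u}^2+\Lambda X^m\ ,\qquad\E=1+\norma{\nabla\tilde u}^2+X^{m+d-1}\ .
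\]

\begin{lemma}\label{lyap}
For $\delta_0$ small and $\Lambda$ large one has, along the solutions, $\Phi+\norma u_1^2+X^{2d}\leq C\E$ and
\begin{equation}\label{ito}
d\Phi\leq(C-\E)\,dt+dM\ .
\end{equation}
Here $M$ is a local martingale with $d\langle M\rangle\leq C\Phi^{2-2/m}dt$. If $d\geq3$, then also $d\langle M\rangle\leq C\E\,dt$.
\end{lemma}

\proof The derivatives $\G'$ and $\G''$ with respect to $X$ are bounded in $H$, and $\norma\G_1+\norma\G_{L^4}^2\leq C\langle X\rangle^{3/2}$. Since $\tilde u\in V$ for almost every time, this gives the first inequality. By Poincar\'e's inequality in the strip which supports $\G$,
\[
|\langle u\cdot\nabla u,\tilde u\rangle|=|\langle u\cdot\nabla\tilde u,\G\rangle|\leq C\delta_0\norma{\nabla\tilde u}^2+\norma\G_{L^4}^2\norma{\nabla\tilde u}\ .
\]
We have $d\G=(F\G'+\frac12\G'')dt+\G'dW$. So It\^o's formula gives, for small $\delta_0$,
\[
d\norma{\tilde u}^2\leq\big(-\norma{\nabla\tilde u}^2+C\langle X\rangle^{\max(3,2d)}\big)dt-2\langle\G',\tilde u\rangle\,dW\ .
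\]
Moreover $dX^m\leq(C-cX^{m+d-1})dt+mX^{m-1}dW$, and $m+d-1=\max(4,2d)$. This proves \eqref{ito}, with $d\langle M\rangle\leq C(\norma{\tilde u}^2+X^{2m-2})dt$. For $d\geq3$ one has $2m-2=m+d-1$. \qed

By It\^o's formula, $P_t\Phi^j\leq e^{-ct}\Phi^j+C_j$ for every $j\geq1$. The time averages of $\Ex\,\E$ are bounded, and $H^1$ is compactly embedded in $L^2$. So the Krylov--Bogolyubov argument gives a stationary measure $\mathfrak m$, with $\int\Phi\,d\mathfrak m<\infty$.

For two solutions $\zeta$ and $\zeta'$ we put $\Delta_t=\min(1,\norma{\zeta(t)-\zeta'(t)})$. We also put $Y_t=\exp(C_0\int_0^t\E)$, computed along the first solution.

\begin{lemma}\label{lip}
Let $\zeta$ and $\zeta'$ be driven by $W$ and $W+\int_0^\cdot k$. If $C_0$ is large enough, then $\Delta_1\leq Y_1(\Delta_0+\norma k_{L^2(0,1)})$.
\end{lemma}

\proof We may assume that $e:=\Delta_0+\norma k_{L^2}<1$. Put $x=X'-X$. Since $F'$ is bounded above, $|x|\leq Ce$, and then $|\dot x|\leq C\langle X\rangle^{d-1}e+|k|$. The field $v=u'-u-xG_{\delta_0}$ belongs to $L^2(0,1;V)$. Testing the equation of $u'-u$ with $v$, and using $\norma v_{L^4}^2\leq C\norma v\norma{\nabla v}$, we get
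\[
\frac d{dt}\norma v^2\leq C(1+\norma u_1^2)(\norma v^2+x^2)+C\dot x^2\leq C\E(\norma v^2+e^2)+Ck^2\ .
\]
Gronwall's lemma concludes the proof. \qed

\begin{lemma}\label{access}
Let $R>0$, and let $\mathcal B$ be a ball of $\Hc$ centred at $0$. For all large $t$ one has $\inf_{\Phi(\zeta)\leq R}P_t(\zeta,\mathcal B)>0$.
\end{lemma}

\proof If the speed at time $r$ is $X(0)\max(1-r,0)$, the solution decays exponentially after time $1$, uniformly on $\{\Phi\leq R\}$. By lemma \ref{A1} it is enough to bound from below the probability that $X$ is close to this path in $C^{2/5}[0,t]$. For $X(0)+W$ the bound follows from the Cameron--Martin formula, because centred balls of $C^{2/5}$ have positive Wiener measure. By Girsanov's theorem, the law of $X$ has density $\exp\big(\int_{X(0)}^{X(t)}F-\frac12\int_0^t(F^2+F')(X)\big)$ with respect to that of $X(0)+W$. This density is bounded below on bounded sets of paths. \qed

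\subsection{The coupling.}

\begin{lemma}\label{couple}
For all $R,\epsilon>0$ there are $r,C_1>0$ with the following property. If $\Phi(\zeta(0))\leq R$ and $\Delta_0\leq r$, there is a path $W'$ on $[0,2]$, depending measurably on $W$ and on the two data, whose law is within $C_1\Delta_0$ of Wiener measure in total variation. If $\zeta'$ is driven by $W'$, then $\Delta_2\leq\rho Y_2\Delta_0$, for a random variable $\rho\geq0$ with $\Ex\rho\leq\epsilon$.
\end{lemma}

\proof We first work on $[0,1]$, with data near a fixed $\zeta_*$. Let $\mathcal J$ be the derivative of $\zeta(1)$ with respect to the datum, and $\mathcal A:L^2(0,1)\to\Hc$ its derivative with respect to $k$, both at $\zeta_*$ and $k=0$. Their norms are at most $Y_1$, and $\mathcal J$ is compact by lemma \ref{A1}. The variation $c$ of $X$ solves $\dot c=F'(X)c+k$, so it can be any $H^1$ function vanishing at $0$. By theorem \ref{control}, $\mathcal A$ has almost surely dense range.

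As in \cite{HM06}, put $\mathcal K=-\mathcal A^*(\mathcal A\mathcal A^*+\lambda)^{-1}\mathcal J$. The operators $\lambda(\mathcal A\mathcal A^*+\lambda)^{-1}$ are contractions which tend strongly to zero as $\lambda\to0$. Hence $\mathcal J+\mathcal A\mathcal K=\lambda(\mathcal A\mathcal A^*+\lambda)^{-1}\mathcal J$ tends to zero in norm. For small $\lambda$ we get
\begin{equation}\label{K}
\Ex\big(\norma{\mathcal J+\mathcal A\mathcal K}/Y_1\big)<\epsilon/2\ .
\end{equation}
This remains true if $\mathcal K$ is replaced by $0$ where its norm exceeds a large constant. It is also stable under perturbations of $\mathcal K$ which are small in mean operator norm.

Let $(k_j)$ be an orthonormal basis of $L^2(0,1)$, and put $\eta_j=\int k_j\,dW$. Since $\mathcal K$ takes values in the separable space of compact operators, we can therefore assume that it is a smooth compactly supported function of $\eta=(\eta_1,\dots,\eta_N)$, with range in the span of $k_1,\dots,k_N$.

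Take $k=\mathcal K(\eta)(\zeta'(0)-\zeta(0))$ and $W'=W+\int_0^\cdot k$. This shift acts only on $\eta$. It is the identity outside a fixed compact set and is $O(\Delta_0)$-close to the identity in $C^1$. By the change of variables formula it changes the law by $O(\Delta_0)$ in total variation.

The ratio $\rho=\Delta_1/(Y_1\Delta_0)$, taken to be $0$ if $\Delta_0=0$, is bounded by lemma \ref{lip}. As the two data tend to $\zeta_*$, its upper limit is at most $\norma{\mathcal J+\mathcal A\mathcal K}/Y_1$, because the solution map is $C^1$. By \eqref{K} and Fatou's lemma, $\Ex\rho\leq\epsilon/2$ for data near $\zeta_*$. A finite covering makes this construction uniform when $\zeta(0)$ lies in a compact set and $\Delta_0$ is small.

Now let $\Phi(\zeta(0))\leq R$. On $[0,1]$ take $W'=W$. Outside an event of probability $\epsilon/2$, the norm of $W$ in $C^{2/5}[0,1]$ is bounded by a constant. Then, by lemma \ref{A1}, $Y_1$ is bounded and $\zeta(1)$ lies in a fixed compact set, and we use the above shift on $[1,2]$. On the exceptional event we take $W'=W$ and $\rho=1$. \qed

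\subsection{Convergence to equilibrium.}

We first prove that
\begin{equation}\label{equi}
\lim_{\zeta'\to0}\ \sup_{j\geq0}\norma{P_{2j}(\zeta',\cdot)-P_{2j}(0,\cdot)}_*=0\ .
\end{equation}
Let $\zeta(0)=0$. We use \eqref{ito}, the inequality $P_2\Phi\leq e^{-2c}\Phi+C$, and the strong law for martingales whose increments have bounded second moments. They give a constant $C_2$ such that the event
\begin{equation}\label{event}
\int_0^{2j}\E+\sum_{i<j}\Phi(\zeta(2i))\leq Q+C_2j\qquad\text{for all }j
\end{equation}
has probability tending to $1$ as $Q\to\infty$. Take $R=2C_2$, and $\epsilon$ such that $e^{C_0C_2}\epsilon^{1/2}\leq1/2$. For $Q\geq1$ put $Q'=Qe^{C_0Q}\epsilon^{-Q/R}$, and assume that $Q'\Delta_0\leq r$.

On the interval $[2i,2i+2]$ we apply lemma \ref{couple} if $\Phi(\zeta(2i))\leq R$ and $\Delta_{2i}\leq Q'2^{-i}\Delta_0$. Otherwise we use the same noise for both solutions. The law of the resulting path $W'$ is within $2C_1Q'\Delta_0$ of Wiener measure.

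The product of the factors $\rho/\epsilon$ over the intervals where the lemma was applied is a nonnegative supermartingale. So it stays below $Q$ with probability at least $1-1/Q$. Suppose that this happens and that \eqref{event} holds. We claim that $\Delta_{2j}\leq Q'2^{-j}\Delta_0$ for all $j$. If this is true for the indices smaller than $j$, then by \eqref{event} the lemma was applied at least $j/2-Q/R$ times. Hence
\[
\Delta_{2j}\leq e^{C_0(Q+C_2j)}\,Q\,\epsilon^{j/2-Q/R}\Delta_0\leq Q'2^{-j}\Delta_0\ ,
\]
which proves the claim. Letting first $\Delta_0\to0$ and then $Q\to\infty$, we obtain \eqref{equi}.

Consider now two independent solutions with data in a bounded set, observed at even times. By the Lyapunov inequality the pair returns to a fixed sublevel set of $\Phi(\zeta)+\Phi(\zeta')$ after times with uniformly bounded mean. By lemma \ref{access} it therefore enters $\mathcal B\times\mathcal B$ almost surely, and the tail of the entrance time tends to zero uniformly in the data. As $\mathcal B$ is arbitrary, the strong Markov property and \eqref{equi} give $\norma{P_{2j}(\zeta,\cdot)-P_{2j}(\zeta',\cdot)}_*\to0$ uniformly on bounded sets.

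We integrate this with respect to $P_t(\zeta,\cdot)\otimes\mathfrak m$, with $0\leq t\leq2$, and obtain \eqref{conv}. The uniqueness of $\mathfrak m$ follows.

\subsection{The exponential rate.}

For a cost $\mathsf d$, let $\mathcal W_{\mathsf d}$ be the infimum of $\Ex\,\mathsf d$ over the couplings of two laws. We use \cite[Theorem 4.8]{HMS11}, in the following form.

\smallskip
\emph{Let $P_t$ be a Markov semigroup on a Polish space, with a continuous $\Phi\geq0$ such that $P_t\Phi\leq e^{-ct}\Phi+C$. Let $\mathsf d$ be continuous, symmetric, with values in $[0,1]$, and zero exactly on the diagonal. Suppose that for some arbitrarily large $t$ there is $\lambda<1$ such that
\[
\mathcal W_{\mathsf d}(P_t(\zeta,\cdot),P_t(\zeta',\cdot))\leq\lambda\,\mathsf d(\zeta,\zeta')
\]
whenever $\mathsf d(\zeta,\zeta')<1$ or $\Phi(\zeta),\Phi(\zeta')\leq4C$. Then some $P_T$ contracts $\mathcal W_{\tilde{\mathsf d}}$ by the factor $1/2$, where $\tilde{\mathsf d}^2=\mathsf d\,(1+\Phi(\zeta)+\Phi(\zeta'))$.}
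\smallskip

Let $d\geq3$. Choose $c>0$ with $\E\geq4c\Phi$, and put $\theta_t=2\eta e^{-c(2-t)}$. By lemma \ref{lyap}, for small $\eta>0$ the process $\exp\big(\theta_t\Phi+\frac14\int_0^t\theta\E-Ct\big)$ is a supermartingale. With $\Psi=e^{\eta\Phi}$, $\varkappa=e^{-2c}<1$ and a small $\alpha\in(0,1/2]$, this gives
\begin{equation}\label{super}
\Big(\Ex\,Y_2^{2\alpha}\Psi(\zeta(2))^2\Big)^{1/2}\leq C_3\Psi(\zeta(0))^\varkappa\ .
\end{equation}
Following \cite{BKS20}, put
\[
\mathsf d(\zeta,\zeta')=\min\big\{1,\ N\norma{\zeta-\zeta'}^\alpha\min(\Psi(\zeta),\Psi(\zeta'))\big\}\ .
\]
Choose $R$ so that $C_3\Psi^\varkappa\leq\Psi/2$ on $\{\Phi>R\}$, and $\epsilon$ so that $C_3\epsilon^\alpha\leq1/2$. With $r,C_1$ given by lemma \ref{couple}, take $N\geq\max(1,r^{-\alpha},4C_1)$.

Let $\mathsf d(\zeta,\zeta')<1$, with $\Psi(\zeta)\leq\Psi(\zeta')$. Then $\Delta_0\leq r$. If $\Phi(\zeta)>R$ we use the same noise for both solutions, and otherwise we use lemma \ref{couple}. In both cases \eqref{super} and the Cauchy--Schwarz inequality give $\Ex\,\mathsf d(\zeta(2),\zeta'(2))\leq\frac12\mathsf d(\zeta,\zeta')$. Correcting the law of $\zeta'(2)$ by a maximal coupling adds at most $C_1\Delta_0\leq\frac14\mathsf d(\zeta,\zeta')$.

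So $P_2$ contracts $\mathsf d$ by the factor $3/4$ on the pairs with $\mathsf d<1$. Since $\mathsf d\leq1$, it does not expand $\mathcal W_{\mathsf d}$ on any pair, and the same contraction holds for every $P_{2j}$. For the pairs with $\mathsf d=1$ in a sublevel set of $\Phi$, we use the independent coupling and lemma \ref{access}, with a ball on which $\mathsf d\leq1/2$.

The quoted theorem thus applies. We use it with the initial laws $P_t(\zeta,\cdot)$, $0\leq t\leq T$, and $\mathfrak m$. Since $\norma\cdot_*\leq2\mathcal W_{\tilde{\mathsf d}}$ and $\Phi$ has polynomial growth, \eqref{expo} follows. \qed

\appendix
\section{Appendix: three auxiliary lemmas.}

The first lemma is the classical two-dimensional theory \cite{Tem01,KS12}, applied after the subtraction of $z$.

\begin{lemma}\label{A1}
For $u_0\in H$ and $X\in C^{2/5}[0,T]$, problem \eqref{NS} has a unique solution $u\in C([0,T];H)\cap L^2(0,T;H^1)$. The map $(u_0,X)\mapsto u$ is $C^1$, and Lipschitz on bounded sets. On bounded sets, $\norma{u(t)}_1$ is bounded for $t$ away from $0$. The derivative of $u(T)$ with respect to $u_0$ is compact on $H$.
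\end{lemma}

\proof Extend $X$ to $\R$ by a bounded linear operator. By \eqref{zl} with $\alpha=2/5$, the map $X\mapsto z$ is bounded into $C([0,T];H^1\cap L^\infty)$. We solve the first equation of \eqref{wphi} with $w(0)=u_0-z(0)$. The estimates
\begin{align*}
\tfrac d{dt}\norma w^2+\norma{\nabla w}^2&\leq C\norma z_{L^\infty}^2\norma u^2,\\
\tfrac d{dt}\norma{w-w'}^2+\norma{\nabla(w-w')}^2&\leq C\norma u_1^2\norma{w-w'}^2+C\norma{z-z'}_{L^\infty}^2(\norma u^2+\norma{u'}^2)
\end{align*}
give existence by Galerkin's method, uniqueness and the Lipschitz property. The equation is a continuous quadratic map of $z$ and of $w\in L^2(V)\cap H^1(V')$, with values in $L^2(V')$. Its linearized Cauchy problem is uniquely solvable, so the implicit function theorem gives the $C^1$ dependence.

On bounded sets, Agmon's inequality $\norma w_{L^\infty}^2\leq C\norma w\norma{Aw}$ gives $\frac d{dt}\norma{\nabla w}^2\leq C(1+\norma{\nabla w}^2)^2$. The uniform Gronwall lemma yields the $H^1$ bound.

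Finally, the linearized solutions $v$ with $\norma{v(0)}\leq1$ form a bounded set of $L^2(V)\cap H^1(V')$, which is precompact in $L^2(H)$. They satisfy $\norma{v(T)}\leq C\norma v_{L^2(H)}$, and compactness follows. \qed

The next lemma is a two-dimensional version of the theorem of Fabre and Lebeau \cite{FL96}. We give a proof because our lower order term has a different form.

\begin{lemma}\label{A2}
Let $\widetilde\Omega\subset\R^2$ be open and connected. On an open time interval, let $\varphi\in C^0H^2\cap C^1H^1$ be divergence free and $\pi\in C^0H^1$. Assume that
\[
|(\partial_t+\Delta)\varphi-\nabla\pi|\leq C_*|\nabla\varphi|\ .
\]
If $\varphi$ vanishes at all times on a fixed nonempty open set, then $\varphi=0$.
\end{lemma}

\proof Let $O$ be the largest open set on which $\varphi$ vanishes at all times. If $O\neq\widetilde\Omega$, there is a disc $O'\subset O$, of radius $R$, with a boundary point $x_*\in\widetilde\Omega\setminus O$. For a small $\delta<R/6$, choose coordinates in which $x_*=(\delta,0)$ and $O'$ has centre $(\delta+R,0)$. Put $S=\{|x-x_*|\leq\delta/4\}$. Outside $O'$ one has $x_1-\delta\leq|x-x_*|^2/2R$. It follows that
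\begin{equation}\label{convex}
Q(x):=x_1^2-x_2^2/2<\delta^2\qquad\text{on }S\setminus(O'\cup\{x_*\})\ .
\end{equation}
In $S$ write $\varphi=\nabla^\perp\psi$, and normalize $\psi$ and $\pi$ to vanish on $S\cap O'$. The function $\Theta=\pi+\im(\partial_t+\Delta)\psi$ satisfies
\begin{equation}\label{system}
|(\partial_t+\Delta)\psi|\leq|\Theta|\ ,\qquad|(\partial_1+\im\partial_2)\Theta|\leq C_*|\nabla^2\psi|\ .
\end{equation}

Fix $t_0$ and $N>0$, and put $\phi=\frac\lambda2(Q(x)-N(t-t_0)^2)$. We claim that, for functions $v$ supported in $S$ and in a fixed compact time interval, and for large $\lambda$,
\begin{gather}
\lambda^{1/2}\|e^\phi v\|\leq C\|e^\phi(\partial_1+\im\partial_2)v\|\ ,\label{car1}\\
\|e^\phi\nabla^2v\|\leq C\delta\lambda^{1/2}\|e^\phi(\partial_t+\Delta)v\|\ .\label{car2}
\end{gather}
The norms are in space and time, and $C$ is an absolute constant. To prove this put $\tilde v=e^\phi v$, and split the conjugated operator into its symmetric and antisymmetric parts $\mathsf S$ and $\mathsf A$. Then
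\[
\norma{(\mathsf S+\mathsf A)\tilde v}^2\geq\norma{\mathsf S\tilde v}^2+((\mathsf S\mathsf A-\mathsf A\mathsf S)\tilde v,\tilde v)\ .
\]
For $\partial_1+\im\partial_2$ the commutator is $\Delta\phi=\lambda/2$, and \eqref{car1} follows.

For $\partial_t+\Delta$ one has $\mathsf S=\Delta+|\nabla\phi|^2-\partial_t\phi$ and $\mathsf A=\partial_t-2\nabla\phi\cdot\nabla-\Delta\phi$. The commutator term is
\[
4\lambda\norma{\partial_1\tilde v}^2-2\lambda\norma{\partial_2\tilde v}^2+\int\big(\lambda^3(4x_1^2-x_2^2/2)-\lambda N\big)|\tilde v|^2\ .
\]
We have $\norma{\nabla\tilde v}^2=\int(|\nabla\phi|^2-\partial_t\phi)|\tilde v|^2-(\mathsf S\tilde v,\tilde v)$, and $2x_1^2-x_2^2\geq\delta^2$ on $S$. So, for large $\lambda$,
\[
\norma{(\mathsf S+\mathsf A)\tilde v}^2\geq\tfrac12\norma{\mathsf S\tilde v}^2+\tfrac12\lambda^3\delta^2\norma{\tilde v}^2\ .
\]
Since $\|e^\phi\nabla^2v\|\leq C(\norma{\mathsf S\tilde v}+\lambda^2\delta^2\norma{\tilde v})$, we get \eqref{car2}.

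Let $\chi$ be the product of a cutoff in $x$, supported in $S$ and equal to $1$ near $x_*$, and of a cutoff in $t$, equal to $1$ near $t_0$. Apply \eqref{car2} to $\chi\psi$ and \eqref{car1} to $\chi\Theta$. By \eqref{convex}, if $N$ is large, the terms containing derivatives of $\chi$ are supported where $2\phi\leq\lambda(\delta^2-\epsilon)$. Here $\epsilon>0$ depends only on the cutoff in $x$. Using \eqref{system} we get
\[
\|e^\phi\nabla^2(\chi\psi)\|\leq CC_*\delta\,\|e^\phi\nabla^2(\chi\psi)\|+O\big(\lambda^{1/2}e^{\lambda(\delta^2-\epsilon)/2}\big)\ .
\]
We take $\delta$ with $CC_*\delta\leq1/2$ and let $\lambda\to\infty$. Then $\nabla\varphi(t_0)=0$ on any disc around $x_*$ on which $\chi(t_0,\cdot)=1$ and $Q>\delta^2-\epsilon$. Such a disc can be chosen independently of $t_0$, and it meets $O'$. So $\varphi$ vanishes on it at all times, which contradicts $x_*\notin O$. \qed

\begin{lemma}\label{A3}
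The profiles of remark \ref{examples} are separating.
\end{lemma}

\proof Suppose that all the $\gamma_k$ take the same values at $s_1,s_2\in\Gamma_a$. Let $s_i(t)$ solve $\dot s=a(s)$ with $s_i(0)=s_i$. The analytic functions $a'(s_i(t))$ have the same Taylor series at $0$, so they coincide. They are the derivatives of $\log|a(s_i(t))|$. Hence $a(s_2(t))=\lambda a(s_1(t))$ for a constant $\lambda\neq0$, and $s_2(t)-s_2=\lambda(s_1(t)-s_1)$.

In case (a) both curves sweep the whole arc in the same direction. An increasing affine bijection of an arc is the identity, so $s_1=s_2$.

In case (b) analyticity gives $a(s_2+\lambda r)=\lambda a(s_1+r)$ for all real $r$. Comparing the maxima of $|a|$ we get $\lambda=\pm1$. The map $s_1+r\mapsto s_2+\lambda r$ then preserves $a\partial_s$. So it is the identity, and again $s_1=s_2$. \qed

\end{document}
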